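# Entropy-maximizing graphons: universality and the multipodality conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Radin, Ren and Sadun conjectured that graphons maximizing entropy under subgraph density constraints are step functions. Using the universal finitely forcible graphons of Cooper, Král' and Martins, we disprove this for general constraints: for one fixed finite family of graphs, the maximizers at *interior* points of the feasible region contain every graphon. We then show that this can happen only at singular maximizers, and we prove the conjecture in its original setting, the edge–triangle model, for all feasible densities. We also prove that all optimizers are step functions in every dense exponential random graph model and in the dense tail problems for subgraph counts.

## 1. Introduction

A *graphon* is a symmetric measurable function $W:[0,1]^2\to[0,1]$. Other standard probability spaces may replace $[0,1]$. Write $t(H,W)$ for the homomorphism density of a finite simple graph $H$, and $w_x=W(x,\cdot)$ for the *row* of $x$. The *entropy* of $W$ is
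$$S(W)=\iint h(W),\qquad h(u)=-u\log u-(1-u)\log(1-u).$$
A graphon is a *step function*, or *multipodal*, if there is a finite partition of its vertices such that it is almost everywhere constant on each product of parts. A *subgraphon* is the restriction to a vertex set of positive measure, with the measure renormalized.

Fix graphs $H_1,\dots,H_k$. Their *feasible region* is the set of vectors $(t(H_i,W))_i$. For feasible $\tau$, let $s(\tau)$ be the maximum of $S(W)$ subject to $t(H_i,W)=\tau_i$ for all $i$. By the large deviation principle of Chatterjee and Varadhan [CV], the maximizers describe almost all large graphs with approximately these densities.

Simulations of the edge–triangle model led Radin, Ren and Sadun [RRS] to the conjecture that the maximizers are multipodal. For general constraints, finitely forcible graphons give exceptions on the boundary of the feasible region, so the question concerns its interior [KRRS1].

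### Previous results

* Kenyon, Radin, Ren and Sadun proved multipodality for edge–star constraints [KRRS1].
* In the edge–triangle model, it is known just above the Erdős–Rényi curve [KRRS2], in certain regions below it (for example [NRS]), and near most of the boundary [RS].
* A preprint of Alvarado, Ramon and Wang [ARW] states a multipodality theorem for analytically independent constraints and *almost every* $\tau$. Its passage to all maximizers involves an isolation hypothesis. We do not use it.
* Exponential random graph models (ERGMs) have constant optimizers when the coefficients other than that of the edge are nonnegative or small [CD]. In general, Eldan and Gross [EG] proved approximation by block models, with a number of blocks depending on the accuracy.
* For upper tails of regular graphs, Lubetzky and Zhao [LZ] determined when the optimizer is constant. Lim, Im, Kim, Nam and Yang [LIKNY] obtained two-step optimizers near the boundary of that regime.

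### New results

**Theorem 1.** There are graphs $H_1,\dots,H_k$ with the following property. For every graphon $U$ there is an interior point of their feasible region at which the entropy maximizer is unique up to weak isomorphism and contains $U$ as a subgraphon.

Thus the conjecture is false for general constraints. The next theorem limits where it can fail.

A *density polynomial* is a finite real linear combination of homomorphism densities. Disjoint unions show that these functions are closed under products. Following [RS], call $W$ *nonsingular* if the functional derivatives of the $t(H_i,\cdot)$ at $W$ are linearly independent on $\{0<W<1\}$.

**Theorem 2.** Each of the following is a step function.

(a) Every maximizer of $S+Q$, for every density polynomial $Q$.

(b) Every minimizer of
$$I_p(W)=\iint \Big(W\log\frac Wp+(1-W)\log\frac{1-W}{1-p}\Big)$$
subject to $t(H,W)\ge\tau$, or subject to $t(H,W)\le\tau$. Here $p,\tau\in(0,1)$ and $H$ is any graph with an edge.

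(c) Every nonsingular constrained entropy maximizer.

(d) Every constrained entropy maximizer at an interior point near which $s$ is $C^2$.

**Theorem 3.** For every feasible pair of edge and triangle densities, every entropy maximizer is a step function.

Part (a) covers the Chatterjee–Diaconis variational problem [CD] for all ERGMs and all parameters. Part (d) covers every *phase* of every model, that is, every open region on which $s$ is analytic. Theorem 3 has no exceptional set and includes the singular maximizers.

We do not bound the number of steps, and the graphs in Theorem 1 are disconnected.

### Methods

Cooper, Král' and Martins [CKM] encode an arbitrary graphon in finitely many densities, using vertex degrees to address the parts of an auxiliary structure. Theorem 1 uses their theorem and this addressing technique. We relax the forcing constraints along a curve that reaches the interior of the feasible region, but only at low entropy.

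Theorems 2 and 3 require a different argument. It uses analytic continuation of positive kernels, in the spirit of Calabi [Ca], followed by Montel's theorem and Ax's theorem. Section 5 also uses the $\varepsilon\log(1/\varepsilon)$ entropy gain from [KRRS1] and the variation of whole rows from [RS].

Notation introduced within a section is local to that section, except for $\sigma$ and $\phi_0$.

## 2. Proof of Theorem 1

We use two published results.

* **[CKM, Theorem 1 and Table 1].** Every graphon $U$ is a subgraphon of a graphon $W_0$ that has finitely many vertex degrees and is *finitely forcible*, meaning that finitely many subgraph densities determine it up to weak isomorphism.
* **[ELS].** The feasible region of finitely many nonisomorphic connected graphs, each with an edge, has nonempty interior.

In the second statement the interior is in fact dense. Indeed, place $W$ and $W'$ on disjoint sets of measures $1-\varepsilon$ and $\varepsilon$. The density of a connected graph $F$ becomes $(1-\varepsilon)^{v(F)}t(F,W)+\varepsilon^{v(F)}t(F,W')$, and the densities of $W'$ can range over an open set.

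It suffices to find a family $H_1,\dots,H_k$ for each $U$ separately. There are only countably many finite families. If each failed for some graphon, all would fail for a weighted disjoint union of those graphons.

**The maximizer.** Let $W_*$ be the disjoint union of $W_0$, the constant $1$, and the constant $1/2$, on sets of measures $0.01$, $\beta=0.02$ and $0.97$. It has finitely many degrees, and no degree occurs in two of the three sets.

Finitely many star densities force this degree distribution. The indicator of each of the three sets is then a polynomial in the degree. Attaching pendant edges therefore expresses densities with vertices restricted to these sets in terms of ordinary densities. We can thus force the absence of edges between the sets, and force each of the three finitely forcible pieces. So $W_*$ is finitely forcible. Also
$$0.47<t(K_2,W_*)<0.48,\qquad S(W_*)\ge0.97^2\log2>h(1/3).$$

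**A curve of densities.** Choose a polynomial $p$ with $p(\beta)=1$ that vanishes at the other degrees of $W_*$. Write $d_W$ for the degree function of $W$. For $m=2,3$ and $z>0$, put
$$J_m(z,W)=\int\prod_{i=1}^m p\big(z\,d_W(x_i)\big)^2\prod_{i<j}\big(1-W(x_i,x_j)\big)\,dx\ \ge0.$$
Choose a finite family $\mathcal F\ni K_2$ of nonisomorphic connected graphs with edges, so large that it forces $W_*$ and that
$$J_m(z,W)=P_m\big(z,(t(F,W))_{F\in\mathcal F}\big)$$
for polynomials $P_2,P_3$. Put $x_F=t(F,W_*)>0$. For $a\in\mathbb R^{\mathcal F}$, let $j_m^a(z)=P_m(z,(x_Fz^{a_F})_F)$.

Set $a^0_F=1-v(F)$. For a positive integer $z$, the numbers $x_Fz^{a_F^0}$ are the densities of the disjoint union of $z$ equal copies of $W_*$. Hence
$$j_2^{a^0}(z)=\beta^2(1-1/z),\qquad j_3^{a^0}(z)=\beta^3(1-1/z)(1-2/z).$$
Both sides are Laurent polynomials, so these identities hold for all $z>0$.

The zeros at $z=1$ are simple, and $j_m^a(1)=0$ for every $a$. Consequently $a^0$ has an open neighbourhood $\mathcal A$, consisting of negative vectors, on which the following hold:

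* $j_2^a<0$ on $[1/3,1)$, and $j_3^a<0$ on $(1,3/2]$;
* $x_{K_2}z^{a_{K_2}}$ exceeds $1$ for $z\le1/3$, and is less than $1/3$ for $z\ge3/2$.

Since $S(W)\le h(t(K_2,W))$, we obtain:

> $(*)$ If $a\in\mathcal A$, $z>0$, and $t(F,W)=x_Fz^{a_F}$ for all $F\in\mathcal F$, then either $W$ is weakly isomorphic to $W_*$ or $S(W)<S(W_*)$.

**Reaching the interior.** Take two equal disjoint copies of $W_*$, and add a small set of vertices joined to everything. The resulting graphon has densities $x_F2^{a_F}$ with $a\in\mathcal A$. All degrees of $W_*$ are below $1/2$. So a sufficiently large star $F_0\notin\mathcal F$ has density greater than $x_{F_0}=t(F_0,W_*)$ in the new graphon.

Interior points are dense. The feasible region of $\mathcal F\cup\{F_0\}$ therefore has an interior point $y=(x_F2^{a_F})_F$ with all exponents rational, $(a_F)_{F\in\mathcal F}\in\mathcal A$, and $a_{F_0}>0$.

For $F\in\mathcal F$, choose positive integers $m_F,n_F$ with $m_Fa_F+n_Fa_{F_0}=0$. Let $H_F$ consist of $m_F$ copies of $F$ and $n_F$ copies of $F_0$, and put $\tau_F=t(H_F,W_*)$.

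The map $u\mapsto(u_F^{m_F}u_{F_0}^{n_F})_{F\in\mathcal F}$ is open on the positive orthant and sends $y$ to $\tau$. Hence $\tau$ is interior to the feasible region of the graphs $H_F$.

Finally, suppose $t(H_F,W)=\tau_F$ for all $F$. Define $z>0$ by $t(F_0,W)=x_{F_0}z^{a_{F_0}}$. Then $t(F,W)=x_Fz^{a_F}$ for all $F\in\mathcal F$. By $(*)$, $W_*$ is the unique maximizer. ∎

## 3. A finiteness theorem

Put $\sigma(u)=e^u/(1+e^u)$. Fix an integer $d$, and for $w\in L^2(\mu)$ let
$$\phi_0(w)=(1,w,w^{\otimes2},\dots,w^{\otimes d})\in\bigoplus_{n=0}^dL^2(\mu)^{\otimes n}.$$
We complexify real Hilbert spaces, writing $(u,v)$ for the bilinear product and $\langle u,v\rangle=(u,\bar v)$. A real symmetric kernel $K$ has *finitely many positive squares* if the matrices $(K(x_i,x_j))_{i,j}$ have a bounded number of positive eigenvalues.

**Proposition 4.** Let $X$ be a compact metric space with a Borel probability measure $\mu$. Let $W:X^2\to(0,1)$ be continuous and symmetric, with distinct rows at distinct points. Suppose there are bounded real symmetric operators $B,B'$ such that
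$$W=\sigma(g),\qquad g(x,y)=(B\phi_0(w_x),\phi_0(w_y)),$$
and such that
$$K(x,y)=\log(1+e^{g(x,y)})+(B'\phi_0(w_x),\phi_0(w_y))$$
has finitely many positive squares. Then $X$ is finite.

### 3.1. Tools

We use the standard theory of finite-dimensional complex analytic sets [GR]. In particular, the common zero set of any family of holomorphic functions is analytic, smooth points are dense, and irreducible sets satisfy the identity and maximum principles.

We also use the Lyapunov–Schmidt reduction. In a complex Banach space, the fixed points of a holomorphic map with compact derivative form, locally, a closed analytic subset of a finite-dimensional submanifold. This follows from the implicit function theorem, because the identity minus the derivative is Fredholm.

Call a kernel on an open subset of a complex Banach space *factorable* if it equals $\langle J\Theta(z),\Theta(z')\rangle$, where $\Theta$ is a holomorphic map into a Hilbert space and $J$ is bounded and self-adjoint. Sums and differences of factorable kernels are factorable. We write $\operatorname{Log}$ for the principal logarithm.

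**Lemma 5.**

(i) If $q$ is factorable near $z_0$, then so is $\operatorname{Log}(1+e^q)$, on a smaller neighbourhood.

(ii) Let $J$ be bounded and self-adjoint, and suppose two families of vectors satisfy $\langle J\theta_i,\theta_j\rangle=\langle\xi_i,\xi_j\rangle$. Then there is a bounded operator $\Lambda$ with $\Lambda\theta_i=\xi_i$. It satisfies $\langle\Lambda u,\Lambda v\rangle=\langle Ju,v\rangle$ on the closed span of the $\theta_i$.

*Proof.* (i) The number $q_0=q(z_0,z_0)$ is real. Put $\delta=\Theta-\Theta(z_0)$ and $\alpha=\langle J\delta,\Theta(z_0)\rangle$. Then
$$q(z,z')-q_0=\alpha(z)+\overline{\alpha(z')}+\langle J\delta(z),\delta(z')\rangle=\langle J_1\theta(z),\theta(z')\rangle,$$
where $\theta=(\varepsilon,\alpha/\varepsilon,\|J\|^{1/2}\delta)$ and $J_1$ is self-adjoint of norm at most $1$. By choosing $\varepsilon$ and then the neighbourhood, we can make $\|\theta\|$ arbitrarily small.

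Write $\operatorname{Log}(1+e^{q_0+u})=\sum c_nu^n$, with real $c_n$. The map $\bigoplus|c_n|^{1/2}\theta^{\otimes n}$ and the operator $\bigoplus\operatorname{sgn}(c_n)J_1^{\otimes n}$ give the factorization.

(ii) We have $\|\sum c_i\xi_i\|^2\le\|J\|\,\|\sum c_i\theta_i\|^2$. Extend $\theta_i\mapsto\xi_i$ by linearity and continuity, and by zero on the orthogonal complement. ∎

**Lemma 6.** Let $Y$ be an irreducible analytic set, $X'\subset Y$ a compact set, and $y,y'\in X'$. There is an integer $p\ge1$ with the following property. Any sequence of holomorphic functions $\gamma_n$ on $Y$, with $1+e^{\gamma_n}$ nowhere zero, has a subsequence along which one of the following holds:

* $(\gamma_n(y')-\gamma_n(y))^p\,\sigma'(\gamma_n(y))\to0$;
* for suitable integers $k_n$, the functions $\gamma_n-2\pi ik_n$ converge uniformly on $X'$ to a function $\gamma$ with $1+e^\gamma$ nowhere zero.

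*Proof.* By resolution of singularities [AHV], $Y$ is the image of a connected complex manifold under a proper holomorphic map. So we may assume that $Y$ is such a manifold. Fix a connected, relatively compact open set $Y'\supset X'$.

The functions $e^{\gamma_n}$ omit $0,-1,\infty$. By Montel's theorem, which holds on complex manifolds [Ko], a subsequence converges locally uniformly in the Riemann sphere. By Hurwitz's theorem, the limit either omits all three values or is identically one of them. If it omits them, taking logarithms gives the second alternative.

Suppose the limit is $0$ or $\infty$. Then $|\operatorname{Re}\gamma_n|$ is eventually positive and pluriharmonic on $Y'$. Harnack's inequality and the gradient estimate along a fixed path give
$$|\gamma_n(y')-\gamma_n(y)|\le C|\operatorname{Re}\gamma_n(y)|.$$
Since $\sigma'(\gamma_n(y))=O(e^{-|\operatorname{Re}\gamma_n(y)|})$, the first alternative holds for every $p$.

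Suppose the limit is $-1$. On $Y'$ we have $\gamma_n=(2k_n+1)\pi i+\epsilon_n$, where $\epsilon_n\to0$ and $\epsilon_n$ has no zeros. Harnack's inequality for $-\log|\epsilon_n|$ gives $|\epsilon_n(y')|\le|\epsilon_n(y)|^c$, with $c\in(0,1]$ depending only on $Y',y,y'$. Since $\sigma'(\gamma_n(y))=O(|\epsilon_n(y)|^{-2})$, any $p>2/c$ works. ∎

### 3.2. Proof of Proposition 4

Identify $x$ with $w_x$. Thus $X$ is a compact subset of the complex Banach space $C(X)$.

**Step 1. A positive kernel.** Take a subspace of maximal dimension, consisting of finitely supported real measures, on which $K$ is positive definite. Let $\nu_1,\dots,\nu_r$ be a $K$-orthonormal basis, and put $f_j(x)=\int K(x,y)\,d\nu_j(y)$. By maximality, $K$ is negative semidefinite on the $K$-orthogonal complement. So $\sum_jf_j(x)f_j(y)-K(x,y)$ is positive semidefinite.

Put $\phi=(C\phi_0,f_1,\dots,f_r)$, where $C^2>\|B'\|$. This map is holomorphic near $X$ and real on $X$. Let $E$ be its target Hilbert space. After rescaling $B$ and extending it by zero, we have $g(x,y)=(B\phi(x),\phi(y))$. This formula extends $g$ holomorphically near $X\times X$.

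The kernel $\langle\phi(x),\phi(y)\rangle-\log(1+e^{g(x,y)})$ is positive semidefinite. Hence there is a map $\Phi$ from $X$ into a real Hilbert space, with complexification $\mathcal H$, such that
$$\langle\Phi(x),\Phi(y)\rangle=\langle\phi(x),\phi(y)\rangle-\operatorname{Log}\big(1+e^{\langle B\phi(x),\phi(y)\rangle}\big).\tag{1}$$
By both parts of Lemma 5, $\Phi$ extends holomorphically near each point of $X$.

**Step 2. Analytic pieces.** The operator $E\to C(X)$ given by $\eta\mapsto(\eta,\phi(\cdot))$ is compact, by Arzelà–Ascoli. Every point of $X$ is fixed by $w\mapsto\sigma(g(w,\cdot))$, and this map has compact derivative. So near any $x_0\in X$, the set $X$ lies in a finite-dimensional complex manifold.

By Noetherianity there is a smallest analytic germ at $x_0$ containing the germ of $X$. Choose small irreducible representatives of its components, and intersect each with a sufficiently small compact neighbourhood of $x_0$ in $X$. A holomorphic function on a representative that vanishes on this intersection vanishes identically, since otherwise the germ could be made smaller.

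By compactness, $X$ is therefore covered by finitely many nonempty compact sets $X_b$, contained in irreducible analytic sets $Y_b$, such that:

> **(U)** A holomorphic function on $Y_b$ that vanishes on $X_b$ is zero. Moreover, $\Phi|_{X_b}$ extends holomorphically to $Y_b$.

We take the $Y_b$ so small that $g(z,y)$ and $\langle B\phi(z),\phi(z')\rangle$ have imaginary parts in $(-\pi/2,\pi/2)$ for $z,z'\in Y_b$ and $y\in X$. Fix points $y_b\in X_b$ and a Borel partition of $X$ into sets $X_b'\subset X_b$.

Fix an index $a$ and put $o=y_a$. We will show that $X_a=\{o\}$.

Call $b$ *active* if $g(x,\cdot)$ is nonconstant on $X_b$ for some $x\in X_a$. Let $T$ be the disjoint union of the active pieces, and put
$$\gamma^z=g(z,\cdot)|_T\in C(T)\qquad(z\in Y_a).$$
Steps 3–6 show that $\gamma^z$ is independent of $z$. Suppose, for a contradiction, that it is not.

**Step 3. Using $\gamma$ as a coordinate.** Let
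$$\Omega=\{\gamma\in C(T):1+e^\gamma\text{ has no zeros}\}.$$
Let $\Gamma$ be the group of functions that are constant on each active piece, with values in $2\pi i\mathbb Z$.

For $x\in X_a$, we have in $L^2(\mu)$
$$w_x=\sum_{b\text{ active}}1_{X_b'}\,\sigma(\gamma^x|_{X_b})+\sum_{b\text{ inactive}}1_{X_b'}\,\sigma(g(x,y_b)).\tag{2}$$
Expanding the tensor powers gives
$$\phi(x)=A(\gamma^x)v(x).\tag{3}$$
Here $A(\gamma):\mathbb C^m\to E$ is a linear map that is polynomial in $\sigma(\gamma)$. It is therefore holomorphic and $\Gamma$-invariant on all of $\Omega$. The vector $v(x)$ lists the $f_j(x)$ and monomials in the $\sigma(g(x,y_b))$, so it extends holomorphically to $Y_a$. We include $\phi(o)$ as an additional constant column of $A$, with coefficient zero in $v$.

Let $E'$ be the closed span of $\{\phi(x)-\phi(o):x\in X_a\}$, and let $\Pi$ be the orthogonal projection onto it. For $y$ in an active piece $X_b$, define
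$$(\Delta\gamma)(y)=\gamma(y)-\gamma(y_b),\qquad(\mathcal C\eta)(y)=(B\eta,\phi(y)-\phi(y_b)).$$
The operator $\mathcal C:E\to C(T)$ is compact, and $I-\Delta$ has finite rank. For $x\in X_a$, the function
$$\Delta(\gamma^x-\gamma^o)=\mathcal C(\phi(x)-\phi(o))$$
lies in the range of $\mathcal C\Pi A(\gamma^x)$.

View $\mathcal C\Pi A(\gamma)$ as a matrix with rows indexed by $T$. Choose a minor $D(\gamma)$ of largest size that is nonzero at some $\gamma^x$ with $x\in X_a$. (The empty minor is $1$.) Where $D(\gamma)\neq0$, let $\psi(\gamma)\in E'$ be the unique combination of the chosen columns of $\Pi A(\gamma)$ for which $\mathcal C\psi(\gamma)$ and $\Delta(\gamma-\gamma^o)$ agree on the chosen rows. By Cramer's rule, $D$ and $D\psi$ are holomorphic and $\Gamma$-invariant on $\Omega$.

Put
$$V=\{\gamma\in\Omega:D(\gamma)\ne0,\ \ \Delta(\gamma-\gamma^o)=\mathcal C\psi(\gamma)\}.$$
By the Lyapunov–Schmidt reduction, $V$ is locally a finite-dimensional analytic set. By maximality of the minor, $\gamma^x\in V$ whenever $x\in X_a$ and $D(\gamma^x)\ne0$.

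If $a$ is active, define
$$q(\gamma,\gamma')=\gamma(o)+\overline{\gamma'(o)}-g(o,o)+\langle B\psi(\gamma),\psi(\gamma')\rangle.$$
Otherwise let $q\equiv g(o,o)$. In both cases $q$ is factorable on $\{D\ne0\}$, and it is unchanged when both arguments are translated by the same element of $\Gamma$. We claim that
$$q(\gamma^x,\gamma^{x'})=\langle B\phi(x),\phi(x')\rangle\quad\text{if }x,x'\in X_a\text{ and }D(\gamma^x)D(\gamma^{x'})\ne0.\tag{4}$$

If $a$ is inactive, symmetry makes $g$ constant on $X_a^2$, so (4) holds. If $a$ is active, the vector $\phi(x)-\phi(o)-\psi(\gamma^x)$ lies in $E'\cap\ker\mathcal C$, so its image under $B$ is orthogonal to $E'$. Hence
$$\langle B\psi(\gamma^x),\psi(\gamma^{x'})\rangle=\langle B(\phi(x)-\phi(o)),\phi(x')-\phi(o)\rangle,$$
which again gives (4).

**Step 4. Good discs.** A *good disc* is a holomorphic map
$$\zeta\mapsto(\gamma_\zeta,v_\zeta,\xi_\zeta)\in V\times\mathbb C^m\times\mathcal H,$$
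defined near $0\in\mathbb C$, such that $\zeta\mapsto\gamma_\zeta$ is nonconstant and, with $\eta_\zeta=A(\gamma_\zeta)v_\zeta$,
$$\langle\xi_\zeta,\xi_{\zeta'}\rangle=\langle\eta_\zeta,\eta_{\zeta'}\rangle-\operatorname{Log}\big(1+e^{q(\gamma_\zeta,\gamma_{\zeta'})}\big),\tag{5}$$
$$\exp\big[(\eta_\zeta,\phi(y))-(\xi_\zeta,\Phi(y))\big]=1+e^{\gamma_\zeta(y)}\qquad(y\in T).\tag{6}$$
Its *centre* is the value of $\gamma_\zeta$ at $\zeta=0$. Let $\mathcal G$ be the closure in $\Omega$ of the set of centres. It is $\Gamma$-invariant.

For each active $b$, choose $y_b'\in X_b$ such that $g(x,y_b')\ne g(x,y_b)$ for some $x\in X_a$. Let $p_b$ be given by Lemma 6 for $Y_b,X_b,y_b,y_b'$. Define a holomorphic, $\Gamma$-invariant function on $\Omega$ by
$$F(\gamma)=\prod_{b\text{ active}}\big(\gamma(y_b')-\gamma(y_b)\big)^{p_b}\,\sigma'(\gamma(y_b)).$$

*Claim A. Some centre $\gamma_*$ satisfies $F(\gamma_*)D(\gamma_*)\ne0$.*

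By (U), identities (1) and (3) extend from $X_a$ to $Y_a$, where we treat the variables in (1) one at a time. The exponential of (1) also extends in $x$, for each fixed $y\in X$. Identity (4) and the equation defining $V$ extend wherever $D\ne0$. For these, first multiply by $D^2$, or by its conjugate, in each variable. This clears the denominators and gives identities on all of $X_a$.

The functions $D(\gamma^z)$ and the factors of $F(\gamma^z)$ are not identically zero on the irreducible set $Y_a$. So there is a smooth point at which they are all nonzero and $z\mapsto\gamma^z$ has nonzero derivative. Restricting $(\gamma^z,v(z),\Phi(z))$ to a suitable disc through this point gives a good disc.

*Claim B. For $\delta>0$, the set $\mathcal G_\delta=\{\gamma\in\mathcal G:|F(\gamma)|\ge\delta\}$ is compact modulo $\Gamma$.*

Let $\gamma$ be a centre and let $b$ be active. The equation defining $V$ writes $\gamma|_{X_b}$ as a constant plus a bounded linear functional of $\phi(\cdot)$. So $\gamma|_{X_b}$ extends holomorphically to $Y_b$. By (U), identity (6) holds for all $y\in Y_b$. Hence $1+e^\gamma$ has no zeros on $Y_b$.

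Given a sequence of centres with $|F|\ge\delta/2$, apply Lemma 6 on each active piece in turn. Along the resulting subsequence every factor of $F$ converges, so no factor tends to zero. The subsequence therefore converges in $\Omega$ modulo $\Gamma$. Approximating points of $\mathcal G_\delta$ by centres proves the claim.

**Step 5. Continuation.**

*Claim C. Every $\hat\gamma\in V$ has an open neighbourhood $O$ with the following property. Each centre in $O$ lies in a closed, irreducible, positive-dimensional analytic subset $Z$ of $V\cap O$ such that $Z\subset\mathcal G$.*

Choose $O\subset\Omega\cap\{D\neq0\}$ so small that
$$\operatorname{Log}(1+e^{q(\gamma,\gamma')})=\langle J\Theta(\gamma),\Theta(\gamma')\rangle\quad\text{on }O\times O,$$
as in Lemma 5(i), and that $\lambda(\gamma)=\operatorname{Log}\big((1+e^\gamma)/(1+e^{\hat\gamma})\big)$ is holomorphic on $O$. Put
$$\theta(\gamma,v)=(A(\gamma)v,\Theta(\gamma)).$$

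Take a good disc with centre in $O$, and shrink it so that all $\gamma_\zeta$ lie in $O$. Let $\mathcal S$ be the closed span of the vectors $\theta(\gamma_\zeta,v_\zeta)$. By (5) and Lemma 5(ii), applied to $I\oplus(-J)$, there is a bounded operator $\Lambda$ with $\xi_\zeta=\Lambda\theta(\gamma_\zeta,v_\zeta)$.

By (6), for each $y\in T$ the quantity
$$\kappa(y)=(\eta_\zeta,\phi(y))-(\xi_\zeta,\Phi(y))-\lambda(\gamma_\zeta)(y)$$
has exponential $1+e^{\hat\gamma(y)}$. It is therefore independent of $\zeta$.

Consider the following conditions on $(\gamma,v)\in O\times\mathbb C^m$:
$$\theta(\gamma,v)\in\mathcal S,\qquad(A(\gamma)v,\phi(y))-(\Lambda\theta(\gamma,v),\Phi(y))=\lambda(\gamma)(y)+\kappa(y)\quad(y\in T).$$
They form a possibly infinite linear system $M(\gamma)v=u(\gamma)$, with coefficients holomorphic on $O$. Our disc satisfies it.

Conversely, take any holomorphic disc of solutions whose $\gamma$-component is nonconstant and lies in $V$. Setting $\xi=\Lambda\theta(\gamma,v)$ makes it a good disc. The first condition and Lemma 5(ii) give (5), and the second condition gives (6).

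Let $k$ be the largest rank of $M$ along our disc, and fix a $k\times k$ minor of $M$ that is nonzero somewhere on it. The set
$$\{\gamma\in V\cap O:\operatorname{rank}\,(M(\gamma)\mid u(\gamma))\le k\}$$
is a closed analytic subset of $V\cap O$ containing all $\gamma_\zeta$. Let $Z$ be an irreducible component containing them. Then $\dim Z\ge1$.

The smooth points of $Z$ at which the chosen minor is nonzero are dense in $Z$. Near such a point of $Z$, both $M$ and $(M\mid u)$ have rank $k$, so Cramer's rule gives a holomorphic solution $v(\gamma)$. Each such point is therefore a centre, and $Z\subset\mathcal G$.

**Step 6. The maximum principle.** Put $\delta=|F(\gamma_*)|/2$ and
$$f_0=\frac{F^nD}{F(\gamma_*)^nD(\gamma_*)}.$$
By Claim B, $D$ is bounded on $\mathcal G_\delta$. So for large $n$ we have $|f_0|\le1/2$ at all points of $\mathcal G_\delta$ where $|F|=\delta$.

Give $T$ a probability measure of full support. For small $\varepsilon>0$, the $\Gamma$-invariant function
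$$\chi(\gamma)=\operatorname{Re}f_0(\gamma)+\varepsilon\|e^\gamma\|_2^2$$
attains its maximum on $\mathcal G_\delta$ at a point $\hat\gamma$ with $|f_0(\hat\gamma)|>1/2$. Hence $|F(\hat\gamma)|>\delta$ and $D(\hat\gamma)\ne0$. By continuity, $\hat\gamma\in V$.

The holomorphic function $f(\gamma)=f_0(\gamma)+2\varepsilon\langle e^\gamma,e^{\hat\gamma}\rangle$ satisfies
$$\operatorname{Re}f(\gamma)=\chi(\gamma)-\varepsilon\|e^\gamma-e^{\hat\gamma}\|_2^2+\text{constant}.$$
So $\operatorname{Re}f$ has a strict local maximum on $\mathcal G$ at $\hat\gamma$.

Let $O$ be given by Claim C. Choose a closed ball in $O$, centred at $\hat\gamma$, that meets $V$ in a compact set and on which this maximum is strict. Take centres $\gamma_j\to\hat\gamma$ and the corresponding sets $Z_j$.

Each $Z_j$ is connected. It cannot lie inside the ball, because it would then be compact, and the maximum principle for linear functionals would make it a point. So $Z_j$ meets the boundary sphere. By the maximum principle, there is a point $\gamma_j'\in Z_j$ on that sphere with $\operatorname{Re}f(\gamma_j')\ge\operatorname{Re}f(\gamma_j)$. A limit point of the $\gamma_j'$ lies in $\mathcal G$ and on the sphere, contradicting strictness.

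Thus $\gamma^z$ is independent of $z\in Y_a$.

**Step 7. The inactive pieces.** For inactive $b$, put $c_b(z)=g(z,y_b)$. The first sum in (2) is now independent of $x$. The original formula for $g$ therefore expresses each $c_b$ as a polynomial in the functions $\sigma(c_{b'})$, with $b'$ inactive. This holds on $X_a$, and hence on $Y_a$ by (U).

Ax's theorem [Ax] states the following. If $u_1,\dots,u_n$, with $n\ge1$, are holomorphic germs in one variable that are $\mathbb Q$-linearly independent modulo constants, then
$$\operatorname{trdeg}_{\mathbb C}\mathbb C(u_1,\dots,u_n,e^{u_1},\dots,e^{u_n})\ge n+1.$$

Suppose some $c_b$ is nonconstant, and restrict to a disc in $Y_a$ on which it remains so. Among the $c_b$, choose a maximal family $u_1,\dots,u_n$ that is $\mathbb Q$-linearly independent modulo constants. Every $e^{c_b}$ is algebraic over $\mathbb C(e^{u_1},\dots,e^{u_n})$, and every $c_b$ is a rational function of the $e^{c_{b'}}$. So the transcendence degree above is at most $n$, a contradiction.

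Hence all points of $X_a$ have the same row, and $X_a=\{o\}$. There are finitely many pieces, so $X$ is finite. ∎

## 4. Proof of Theorem 2

**Proposition 7.** Let $Q$ be a density polynomial. Every nonsingular maximizer of $S+Q$ subject to $t(H_i,W)=\tau_i$, $1\le i\le k$, is a step function. The case $k=0$ is allowed.

*Proof.* Let $W$ be such a maximizer. For distinct vertices $i,j$ of a graph $H$, and for $u,v\in L^2[0,1]$, put
$$H_{ij}(u,v)=\int\prod_{l\in N(i)\setminus\{j\}}u(x_l)\prod_{l\in N(j)\setminus\{i\}}v(x_l)\prod_{ll'\in E(H-i-j)}W(x_l,x_{l'})\prod_{l\ne i,j}dx_l.$$
Let $G_H$ be half the sum of the $H_{ij}$ over ordered adjacent pairs. Let $R_H$ be half the sum over ordered nonadjacent pairs. Extend both linearly to density polynomials.

By Cauchy–Schwarz, both have the form $(B\phi_0(u),\phi_0(v))$ with $B$ bounded and symmetric, provided $d$ is large enough. The functional derivative of $t(H,\cdot)$ at $W$ is $G_H(w_x,w_y)$.

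*First variation.* Nonsingularity gives bounded symmetric functions $U_1,\dots,U_k$, supported where $W$ is bounded away from $0$ and $1$, such that the derivative of $t(H_i,\cdot)$ in the direction $U_j$ is $\delta_{ij}$. By the implicit function theorem, adding $\sum a_jU_j$ restores the constraints after each small perturbation considered below. The size of $a$ is of the order of the constraint error.

Suppose $\{W\in\{0,1\}\}$ has positive measure. Passing to $W+\varepsilon(1/2-W)$ then gains entropy of order $\varepsilon\log(1/\varepsilon)$. The change in $Q$ and the cost of restoring the constraints are $O(\varepsilon)$, which contradicts maximality. So $0<W<1$ almost everywhere.

Bounded variations supported where $W$ is bounded away from $0$ and $1$ now give Lagrange multipliers $\lambda_i$. With $Q^*=Q+\sum\lambda_it(H_i,\cdot)$ and $g(x,y)=G_{Q^*}(w_x,w_y)$, we obtain $h'(W)+g=0$. That is, $W=\sigma(g)$ almost everywhere.

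*Second variation.* Replace the vertex measure by $(1+\varepsilon f)\,dx$, where $f$ is bounded, $\int f=0$, and the first-order change of each constraint vanishes. These are $k+1$ linear conditions on $f$.

The constraints are restored with $a=O(\varepsilon^2)$. Since $S+Q^*$ is stationary in the directions $U_j$, this correction changes it by $O(\varepsilon^3)$. So the coefficient of $\varepsilon^2$ in $S+Q^*$ under the reweighting is nonpositive. That coefficient is $\iint K(x,y)f(x)f(y)$, where
$$K=h(W)+Wg+R_{Q^*}(w_x,w_y)=\log(1+e^g)+R_{Q^*}(w_x,w_y).$$

*The space of rows.* Let $\mu$ be the distribution of $w_x$ in $L^2[0,1]$, and let $X$ be its support. The operator $\eta\mapsto[y\mapsto(\eta,\phi_0(w_y))]$ is Hilbert–Schmidt, and $\sigma$ is Lipschitz on $\mathbb R$. Thus $W=\sigma(g)$ places almost all rows in a compact set, and $X$ is compact.

The kernel $\overline W=\sigma\circ G_{Q^*}$ is continuous on $X^2$. By continuity, every $u\in X$ satisfies $u(y)=\overline W(u,w_y)$ for almost every $y$. So the isometric embedding $L^2(\mu)\to L^2[0,1]$ takes the row $\overline W(u,\cdot)$ to $u$. In particular, the rows of $\overline W$ are distinct, and $g$ and $K$ have the forms required in Proposition 4.

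Finally, $K$ is continuous on $X^2$. Approximating point masses by normalized indicators of small balls shows that it has at most $k+1$ positive squares. By Proposition 4, $X$ is finite, so $W$ is a step function. ∎

Parts (a) and (c) of Theorem 2 are special cases of Proposition 7.

For (b), note that $-I_p-S$ is a density polynomial, and that a minimizer is also optimal with $t(H,\cdot)$ fixed at its own value. It suffices to check nonsingularity.

* In the upper tail, comparison with $\max(W,p)$ shows that $W\ge p$. Hence $G_H>0$, and either $W\equiv1$ or $W$ is nonsingular.
* In the lower tail, similarly $W\le p$. Also $t(H,W)>0$, since otherwise a small move towards $p$ would be feasible and better. Thus $\iint WG_H=|E(H)|\,t(H,W)>0$, and $W$ is nonsingular.

For (d), the function $s$ is bounded, and it is $C^2$ near $\tau$. So there is a constant $C$ such that, for all feasible $\tau'$,
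$$s(\tau')\le s(\tau)+\nabla s(\tau)\cdot(\tau'-\tau)+C|\tau'-\tau|^2.$$
Let $-Q(W)$ be the right side evaluated at $\tau'=(t(H_i,W))_i$. Every entropy maximizer at $\tau$ then maximizes $S+Q$, and (a) applies. ∎

## 5. Proof of Theorem 3

Let $W$ maximize entropy at edge density $e$ and triangle density $t$. We also write $e(\cdot)$ and $t(\cdot)$ for these two densities. Pointwise statements about $W$ are understood almost everywhere.

If $t=e^3$, then $W$ is constant by Jensen's inequality. So assume $t\ne e^3$, which implies $0<e<1$. Put $\omega=1$ if $t<e^3$ and $\omega=-1$ otherwise.

Mixing a graphon of edge density $e$ with the constant $e$ does not decrease its entropy, and moves its triangle density continuously to $e^3$. Hence
$$e(W')=e\ \text{ and }\ \omega(t(W')-t)\le0\quad\Longrightarrow\quad S(W')\le S(W).\tag{7}$$

We will twice use the following observation.

> **(J)** Suppose $B$ has positive measure, $W=1$ on $B\times B^c$, and $W$ is triangle-free on $B$. Then the vertices of $B$ have at most two different rows.

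Indeed, $W|_{B^2}$ must maximize entropy among triangle-free graphons with its edge density. By Mantel's theorem, its support has relative measure at most $1/2$, with equality only for the balanced complete bipartite graphon. By Jensen's inequality, $W|_{B^2}$ is a constant multiple of that graphon.

Let $T$ be the integral operator of $W$, and put
$$N(x,y)=\langle w_x,w_y\rangle,\qquad F=\{0<W<1\}.$$

**The case where $F$ is null.** Here $S(W)=0$. So $t$ is the extreme triangle density at edge density $e$, since otherwise mixing would give a graphon of positive entropy at $(e,t)$.

If $t=e^{3/2}$, equality holds in $\operatorname{tr}T^3\le(\operatorname{tr}T^2)^{3/2}\le e^{3/2}$. Then $W$ has rank one and is the indicator of a square.

If $t$ is minimal, we use the theorem of Pikhurko and Razborov [PR]. Up to weak isomorphism, $W$ is either triangle-free, or the join of a triangle-free graphon and a complete multipartite graphon with finitely many parts. By (J), it is a step function.

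**Reduction to singular maximizers.** Now let $F$ have positive measure. By Theorem 2(c), we may assume that $N$ equals a constant $c$ on $F$. We have $c<1$, because $N(x,y)=1$ forces $w_x\equiv1$. If $F$ had full measure, then $T^2$ would have a constant kernel, and $W$ would be constant. So $F^c$ also has positive measure.

Put
$$\mathcal L=\tfrac13t(\cdot)-c\,e(\cdot),\qquad\Psi(u)=\langle u,Tu\rangle-2c\int u,$$
$$d(x)=\int w_x,\qquad\rho(x)=\int h(w_x).$$

**Lemma 8.** We have $\liminf_{\varepsilon\downarrow0}\omega(\mathcal L(W_\varepsilon)-\mathcal L(W))/\varepsilon\ge0$ for each of the following families.

1. $W_\varepsilon$ moves $W$ by $\varepsilon$ towards $1/2$ on a fixed symmetric subset of $F^c$ of measure at most $|F^c|/2$.
2. $W_\varepsilon$ has a new independent vertex class of mass $\varepsilon$ with a fixed row $u$, where $0\le u\le1$. The old measure is scaled by $1-\varepsilon$.
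3. $W_\varepsilon$ is $W$ with vertex measure $(1+\sqrt\varepsilon f)\,dx$, where $f$ is bounded, $\int f=\int fd=0$ and $\int f\rho\ge0$.

*Proof.* In each case $e(W_\varepsilon)=e+O(\varepsilon)$ and $S(W_\varepsilon)\ge S(W)-O(\varepsilon)$. The measure of $\{W_\varepsilon\in\{0,1\}\}$ stays bounded away from zero.

Restore the edge density by an $O(\varepsilon)$ change on a fixed set where $W$ is bounded away from $0$ and $1$. This costs $O(\varepsilon)$ in entropy. It changes $\mathcal L$ by $o(\varepsilon)$, because the derivative of $\mathcal L$ on that set is $N-c+o(1)=o(1)$.

If the lemma fails, then for some $\alpha>0$ and arbitrarily small $\varepsilon$, the resulting graphon $W'$ satisfies $\omega(t(W')-t)\le-3\alpha\varepsilon$. Mix it with the constant $e$, giving the constant weight $\alpha\varepsilon$. This changes the triangle density by at most $3\alpha\varepsilon$ and gains entropy of order $\varepsilon\log(1/\varepsilon)$. This contradicts (7). ∎

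The first family gives
$$W=1\text{ where }\omega(N-c)<0,\qquad W=0\text{ where }\omega(N-c)>0.\tag{8}$$
For the second family, the derivative of $\mathcal L$ is $\Psi(u)-\int\Psi(w_x)\,dx$. Hence
$$\text{almost every row minimizes }\omega\Psi\text{ over }\{u:0\le u\le1\}.\tag{9}$$

### 5.1. The case $\omega=-1$ does not occur

Put $F_x=\{0<w_x<1\}$. Perturb $w_x$ in both directions by small multiples of the indicator of $\{\delta<w_x<1-\delta\}$, and let $\delta\downarrow0$. By (9), $W=0$ on $F_x^2$. By (8), $N\le c$ there. Continuity of the inner product then gives $\|w_y\|_2^2\le c$ for almost every $y\in F_x$.

By symmetry, almost every $(x,y)\in F$ satisfies
$$\|w_x\|_2^2,\ \|w_y\|_2^2\le c=\langle w_x,w_y\rangle,$$
so $w_x=w_y$. But then $W(y,z)=W(x,z)>0$ for $y,z\in F_x$, a contradiction.

### 5.2. The case $\omega=1$

Let $X\subset L^2[0,1]$ be the support of the distribution of rows. We must show that $X$ is finite.

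We identify a Borel subset of $X$ with the set of vertices whose rows lie in it. A vertex set $I$ is *independent* if $W=0$ on $I^2$. Call a set of rows *coherent* if all its inner products, including the squared norms, exceed $c$. By (8), every finite coherent subset of $X$ has an open independent neighbourhood in $X$.

**Lemma 9.** Every infinite subset of $X$ has an infinite coherent subset. Every $u\in X$ either has an independent neighbourhood, or is an isolated point on whose vertices all other rows equal $1$.

*Proof.* Let $u$ minimize $\Psi$, and suppose $\|u\|_2^2\le c$. Put $B=\{u<1\}$, which has positive measure because $c<1$. We claim that $W=1$ on $B\times B^c$ and that the vertices of $B$ have finitely many rows.

Minimality gives $Tu\ge c$ on $B$ and $Tu=c$ on $F_u=\{0<u<1\}$. It also shows that $T$ is positive semidefinite on functions supported in $F_u$.

Suppose first that $F_u$ is null. On $B$ we have $c\le Tu\le|B^c|\le c$. So $W=1$ on $B\times B^c$, and $|B^c|=c$. Since $N\le c$ wherever $W>0$, the graphon is triangle-free on $B$. The claim follows from (J).

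Suppose instead that $F_u$ has positive measure. If it contained an independent set $I$ of positive measure, semidefiniteness would give $W=0$ on $I\times F_u$. On $I$ we would then have
$$c=Tu\le|\{u=1\}|<\|u\|_2^2\le c,$$
which is impossible.

The rows of squared norm greater than $c$ are covered by countably many independent sets. So almost every $y\in F_u$ satisfies $\|w_y\|_2^2\le c=\langle u,w_y\rangle$, and therefore $w_y=u$. Now if $u(z)=0$, then $w_z$ vanishes on $F_u$, so $Tu(z)\le|\{u=1\}|<c$. Hence $\{u=0\}$ is null and $B=F_u$. This proves the claim.

By the claim, all but finitely many elements of $X$ equal $1$ on $B$. So $u$ is not a weak limit of distinct elements of $X$. If $u\in X$, it is therefore isolated. In the first case its vertices lie in $B$ and form an independent set. In the second case its vertices form $B$, and all other rows equal $1$ there. Points of $X$ with squared norm greater than $c$ have independent neighbourhoods, so the second assertion of the lemma follows.

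For the first assertion, take distinct $u_n$ in the given set that converge weakly to some $u$. Since $T$ is compact, (9) shows that $u$ minimizes $\Psi$. By the above, $\|u\|_2^2>c$. So for large $n$, both $\|u_n\|_2^2$ and $\lim_m\langle u_n,u_m\rangle=\langle u_n,u\rangle$ exceed $c$. A coherent subsequence can now be chosen inductively. ∎

**Lemma 10.** Let $I,I'$ be independent. Outside a null set of $x\in I$, the restrictions $w_x|_{I'}$ take at most $3^{11}$ values.

*Proof.* Since $W=0$ on $I^2$, we may assume that $I$ and $I'$ are disjoint.

Put $M=W(c-N)$, which equals $\max(c-N,0)$ by (8). Apply the third family in Lemma 8, replacing $f$ by $-f$ if necessary. The term of order $\sqrt\varepsilon$ in $\mathcal L$ vanishes by (9). We obtain $\langle f,Mf\rangle\le0$ whenever $f\perp1,d$. So $M$ has at most two positive eigenvalues.

The kernel $M$ vanishes on $I^2$. It follows that it has rank at most two on $I\times[0,1]$. Otherwise there would be functions $f_1,f_2,f_3$ supported in $I$, and functions $g_1,g_2,g_3$, with $\langle Mf_i,g_j\rangle=\delta_{ij}$. For large $r$, the form $M$ would be positive definite on the three-dimensional span of the $g_i+rf_i$.

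The nonnegative functions in a space of dimension at most two have at most three different nonempty supports. So $1_{\{M>0\}}$ has rank at most three on $I\times[0,1]$.

Let $E=\{N=c\}\cap(I\times I')$. A triangle has at most one vertex in each of $I$ and $I'$. So changing $W$ on $E$ and its transpose leaves $\mathcal L$ exactly unchanged. By averaging and strict concavity of $h$, the graphon $W$ equals a constant $p$ on $E$. Thus
$$W=1_{\{M>0\}}+p1_E\quad\text{on }I\times I'.$$

We claim that this block has rank at most $11$. We may assume that $p>0$ and $|E|>0$. Let $f$ and $f'$ be bounded functions supported in $I$ and $I'$ respectively, both orthogonal to $1,d,\rho$. Require also that $f$ be annihilated by the kernels $M$ and $1_{\{M>0\}}$. These are at most eight conditions on $f$ and three on $f'$. It suffices to show that they force
$$\delta:=\iint_Ef(x)f'(y)\,dx\,dy=0.$$

If not, rescale so that $f$ and $f'$ are small and $\delta>0$. Use the vertex measure $(1+f+f')\,dx$. This raises the edge density by $2p\delta$ and the entropy by $2h(p)\delta$. By (9), it changes $\mathcal L$ by $-2\langle f,Mf'\rangle=0$. It does not change $N$ on $I\times I'$, because the common neighbours lie outside $I\cup I'$.

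Let $m$ be the new measure of $E$, and put $\theta=1-\delta/m\in(0,1)$. Replace $p$ by $\theta p$ on $E$ and its transpose. This restores the edge density and preserves $\mathcal L$, so it also restores the triangle density. The total change in entropy is
$$2m\big(h(\theta p)-\theta h(p)\big)>0,$$
contradicting maximality. This proves the claim.

The restricted rows therefore lie in a space of dimension at most $11$ and take values in $\{0,p,1\}$. There are at most $3^{11}$ of them. ∎

If $I$ is open in $X$, continuity extends Lemma 10 to all rows in $I$.

**Conclusion of the proof.** Say that two rows *agree near* $y\in X$ if they coincide almost everywhere on some neighbourhood of $y$. This is an equivalence relation. By the Lindelöf property, two distinct rows fail to agree near some point.

Suppose that $X$ is infinite, and take an infinite coherent set $\Sigma_0\subset X$. Each finite subset of $\Sigma_0$ lies in an open independent set. So, by Lemmas 9 and 10, $\Sigma_0$ has only finitely many equivalence classes near any given point.

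Recursively choose a point $y_n$ near which the rows of $\Sigma_{n-1}$ do not all agree. Choose an infinite equivalence class $\Sigma_n\subset\Sigma_{n-1}$ near $y_n$, and a row $u_n\in\Sigma_{n-1}\setminus\Sigma_n$. The points $y_n$ are distinct, and for $m>n$ the rows $u_n$ and $u_m$ do not agree near $y_n$.

By Lemma 9, some $3^{11}+1$ of the $y_n$ form a coherent set, and so lie in an open independent set $I'$. The corresponding $u_n$ lie in an open independent set $I$ and have pairwise different restrictions to $I'$. This contradicts Lemma 10.

Hence $X$ is finite and $W$ is a step function. ∎
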